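\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title[Critical points and tangent maps of Smith maps]{Discreteness of the critical set and uniqueness of tangent maps for Smith maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonconstant Smith map of dimension $n\geq 3$, for any smooth semicalibration, has isolated critical points. At each of them the map converges at a power rate to a unique tangent map, which is a cone over a minimal isometric immersion of a round sphere. Unique continuation and the optimal regularity follow. The results hold equally for weakly conformal $n$-harmonic maps. The proof uses a singularity degree analogous to that of \cite{MPSS} for semicalibrated currents.
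\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the points at which a conformal parametrization of a semicalibrated submanifold degenerates. We start with the definitions.

\begin{definition}\label{d:smith}
Let $n\geq 3$. Let $(L,h)$ be a connected oriented Riemannian $n$-manifold without boundary, and let $\omega$ be an $n$-form on a Riemannian manifold $(M,g)$, all smooth. For $u\in C^1(L,M)$ put $\lambda:=|du|/\sqrt n$ and $\Crit(u):=\{\lambda=0\}$.

If $\omega$ is a \emph{semicalibration}, that is, has comass at most $1$, we call $u$ a \emph{Smith map} when $u^*\omega=\lambda^n\vol_h$.

For arbitrary $\omega$, we call $u$ a \emph{conformal solution} when $u^*g=\lambda^2h$ and $u$ is stationary, under compactly supported variations, for
\[
\mathcal E(u):=\int_L(\lambda^n\vol_h-u^*\omega).
\]
\end{definition}

When $\omega$ is a semicalibration, the integrand of $\mathcal E$ is nonnegative by Hadamard's inequality. It vanishes exactly where $du$ is zero or is conformal onto a calibrated plane. Hence every Smith map is a conformal solution. For $\omega=0$ the conformal solutions are the weakly conformal $n$-harmonic maps. We include $C^1$ regularity in the definition, since it is known for $W^{1,n}$ solutions in the calibrated settings of \cite{CKM,IP}.

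For $n=2$ and $\omega$ an almost Hermitian form, Smith maps are pseudoholomorphic curves. Their theory rests on a few local facts: unique continuation holds, critical points are isolated, and the map has a nonzero leading term at each of them \cite{HW,MS}. Smith \cite{Smi} proposed the higher-dimensional equation as a mapping approach to calibrated geometry \cite{HaLa}. Cheng, Karigiannis and Madnick \cite{CKM} proved $C^{1,\alpha}$ regularity, removability of point singularities and bubble tree compactness in the associative case. The local facts above were left open, in particular the size of the critical set; see also \cite{IK}. The obstacle is that the equation degenerates precisely on $\Crit(u)$.

The same maps appear as \emph{conformal curves}, the case of distortion one in Pankka's theory of quasiregular curves \cite{Pan}. General quasiregular curves can fail to be discrete \cite{IVV}. Ikonen and Pankka \cite{IP} showed that for certain constant calibrations all conformal curves are M\"obius maps. Recently Iliashenko \cite{Ili} has studied flat critical points of weakly conformal maps through the branch points of area-minimizing currents. We know of no earlier proof that the critical set is discrete in general, even for a Euclidean domain and target.

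Our main result describes every critical point. For integers $k\geq1$ set
\[
I_k:=\sqrt{\frac{k(k+n-2)}{n-1}}.
\]
Let $(S,g_S)$ be the unit $(n-1)$-sphere. By a \emph{link of order $k$} we mean a map $f$ from $S$ to a Euclidean space whose components are spherical harmonics of degree $k$, with $|f|=1$ and $df\cdot df=I_k^2g_S$. By Takahashi's theorem \cite{Tak}, these are the minimal isometric immersions of the sphere of radius $I_k$ into a unit sphere.

\begin{theorem}\label{t:main}
Let $u$ be a nonconstant conformal solution, for instance a Smith map. Then $\Crit(u)$ is discrete and $u$ is smooth on its complement. For each $p\in\Crit(u)$ there are $c,\beta>0$ and a link $f:S\subset T_pL\to T_{u(p)}M$ of some order $k\geq2$ such that
\begin{equation}\label{e:expansion}
\exp_{u(p)}^{-1}u(\exp_px)=c\,|x|^{I_k}f\Big(\frac{x}{|x|}\Big)+O(|x|^{I_k+\beta}).
\end{equation}
The expansion may be differentiated once. For $j\geq 1$ and $\alpha\in(0,1]$, the map $u$ is $C^{j,\alpha}$ near $p$ if and only if $j+\alpha\leq I_k$. If $u$ is a Smith map, the cone over $f$ is calibrated by $\omega_{u(p)}$.
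\end{theorem}

The cone over a link of order $k\ge2$ has negative scalar curvature, so no critical point is flat. On the analytic side, Theorem \ref{t:main} shows that $du$ cannot vanish to infinite order and that the fibres of $u$ are discrete. It also has the following consequences.

\begin{corollary}\label{c:general}\leavevmode
\begin{itemize}
\item[(i)] Every conformal solution is locally $C^{1,\alpha}$ with $\alpha=\sqrt{2n/(n-1)}-1$.
\item[(ii)] Two conformal solutions for the same data which agree on a nonempty open set agree on $L$.
\item[(iii)] Let $L$ be closed, let $u$ be a nonconstant Smith map and let $T=u_\sharp[L]$. Then $Z=u^{-1}(\Sing T)$ is closed and countably $(n-2)$-rectifiable, and $u:L\setminus Z\to\Reg T$ is a finite covering.
\item[(iv)] A weakly conformal $n$-harmonic map $u\in C^1(\R^n,\R^N)$ with $|du|=O(|x|^{\gamma})$ at infinity, for some $\gamma<I_2-1$, is affine.
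\end{itemize}
\end{corollary}

On the geometric side, the links are known for several classical calibrations. In the next statement only the pointwise type of $(g,\omega)$ matters, and $\omega$ need not be closed.

\begin{corollary}\label{c:special}
Let $u$ be a nonconstant Smith map.
\begin{itemize}
\item[(i)] If $\omega$ is the associative form of a $G_2$-structure, every critical point has $I_k=\sqrt6$, and $u$ is locally $C^{2,\sqrt6-2}$.
\item[(ii)] If $\omega$ is the coassociative form, every critical point has $I_k=4$, and $u$ is locally $C^{3,1}$.
\item[(iii)] If $\omega$ is the special Lagrangian form of an $SU(n)$-structure, $u$ is a smooth immersion.
\end{itemize}
\end{corollary}

All exponents in these corollaries are optimal, and every order $k\ge2$ occurs in Theorem \ref{t:main}; see Section \ref{s:examples}. We also bound the number of critical points in a ball in Theorem \ref{t:count}.

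\subsection{Structure of the article and comparison to \cite{MPSS}}
Part \ref{pt:degree} defines the singularity degree of a map and proves that critical points are isolated. Part \ref{pt:unique} proves the decay to a unique tangent map. Part \ref{pt:cons} contains the consequences and the examples.

The strategy has a parallel in the work of Minter, Parise, Skorobogatova and Spolaor \cite{MPSS} on semicalibrated currents, which builds on \cite{DLSk,Spo}. One finds a frequency which stays monotone in the presence of $d\omega$, identifies its limit with the homogeneity of all blow-ups, and proves power decay when that limit exceeds $1$. The implementation differs in three ways.
\begin{itemize}\item The example in \cite[Part 4]{MPSS} shows that a frequency measured from a plane fails in the semicalibrated class, and a center manifold is used there instead. We use no reference surface. Our frequency is built from the conformal factor $\lambda$.
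\item In \cite{MPSS} the term that is linear in $d\omega$ is absorbed into a square, leaving an error quadratic in $d\omega$. We perform this absorption pointwise in the Gauss equation, where it gives an upper bound on the Ricci curvature.
\item Monotonicity comes from the maximum principle and not from variational identities. We use that the Ricci curvature of a conformal metric, in the direction of the gradient of the conformal factor, is a normalized $n$-Laplacian. This fact was exploited for lower curvature bounds by Bonini, Ma and Qing \cite{BMQ,MQ}. The trace of the same identity gives the subharmonicity of $\lambda^{(n-2)/2}$ used in \cite{IP}, which by itself does not control the zeros of $\lambda$.
\end{itemize}

\section{Preliminaries and notation}

We write $B_r$ for the geodesic ball about a fixed point $p\in L$, $\rho$ for the distance from $p$, and $\phi:=\log\lambda\in[-\infty,\infty)$. Constants $C$ may change from line to line and, unless stated otherwise, may depend on $u$. By Nash's theorem we may work under the following assumption.

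\begin{assumption}\label{a:main}
$u$ is a conformal solution. A neighborhood of $u(\overline{B}_{r_0})$ in $M$ is isometrically embedded in $\R^N$, with $u(p)=0$. We use normal coordinates on $B_{r_0}$. The radius $r_0<1$ is small, in terms of local bounds for $h$, $\omega$, $\lambda$ and the embedding. In particular it can be chosen locally uniformly in $p$.
\end{assumption}

Let $\mathrm{II}$ be the second fundamental form of $M$. In an oriented orthonormal frame, the Euler--Lagrange system of $\mathcal E$ reads
\begin{equation}\label{e:EL}
\dv_h(\lambda^{n-2}\nabla u)=\mathcal H(u,du):=\lambda^{n-2}\sum_i\mathrm{II}(\partial_iu,\partial_iu)-d\omega(\,\cdot\,,\partial_1u,\dots,\partial_nu)^\sharp .
\end{equation}
The right side is homogeneous of degree $n$ in $du$, and $|\mathcal H|\leq\Lambda\lambda^n$ with $\Lambda\leq C(n)(\|\mathrm{II}\|_\infty+\|d\omega\|_\infty)$. We use two standard facts.
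\begin{itemize}
\item[(R1)] A Lipschitz weak solution of $\dv_h(|dv|^{n-2}\nabla v)=F$ with $F$ bounded obeys interior $C^{1,\alpha}$ estimates. They depend only on the dimensions, on $\|dv\|_\infty$ and $\|F\|_\infty$, and on bounds for $h$ \cite{Uhl,Tol,HL}.
\item[(R2)] Where $\lambda$ is bounded above and below, \eqref{e:EL} is uniformly elliptic. There, Schauder theory improves (R1) to estimates of every order.
\end{itemize}

Thus on $\{\lambda>0\}$ the map $u$ is a smooth isometric immersion for the metric $\tilde h=\lambda^2h$. Let $A$ be its second fundamental form in $\R^N$. Its mean curvature vector is $H=\Delta_{\tilde h}u=\lambda^{-n}\mathcal H$. This is a smooth function of the point and the oriented tangent plane, and $|H|\leq\Lambda$.

\begin{lemma}\label{l:key}
At a point where $\lambda>0$, let $e$ be an $h$-unit vector and $X=e/\lambda$. Then
\begin{multline}\label{e:key}
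\Delta\phi+(n-2)\nabla^2\phi(e,e)+(n-2)\big(|\nabla\phi|^2-\langle\nabla\phi,e\rangle^2\big)\\
=\Ric_h(e,e)+\lambda^2\big(|A(X,\cdot)|_{\tilde h}^2-\langle H,A(X,X)\rangle\big).
\end{multline}
On $\overline B_{r_0}$ the right side is at least $-C_0$, where $C_0:=\sup|\Ric_h|+\frac14\Lambda^2\sup\lambda^2$.
\end{lemma}

\begin{proof}
The formula for a conformal change of metric and the Gauss equation give
\begin{gather*}
\Ric_{\tilde h}=\Ric_h-(n-2)(\nabla^2\phi-d\phi\otimes d\phi)-\big(\Delta\phi+(n-2)|\nabla\phi|^2\big)h,\\
\Ric_{\tilde h}(X,X)=\langle H,A(X,X)\rangle-|A(X,\cdot)|_{\tilde h}^2.
\end{gather*}
Comparing them yields \eqref{e:key}. Finally, $\langle H,A(X,X)\rangle\leq|A(X,X)|^2+\frac14|H|^2$.
\end{proof}

\part{Singularity degree of critical points}\label{pt:degree}

\section{Main results}

For $0<r\leq r_0$ define
\[
\ell(r):=e^r\max_{\partial B_r}\lambda,\qquad \sigma(r):=\log r-r .
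\]
The function $\sigma$ is increasing. Our starting point is a three spheres theorem.

\begin{proposition}\label{p:freq}
Let $u$ be as in Assumption \ref{a:main} and nonconstant on $L$. Then $\ell$ is positive and nondecreasing, and $\log\ell$ is a convex function of $\sigma$.
\end{proposition}

\begin{definition}
The \emph{frequency} of $u$ at $p$ is $\mathbf I(r):=1+d^+\log\ell/d\sigma$, where $d^+$ is the right derivative. It is nondecreasing and at least $1$. The \emph{singularity degree} is
\[
\mathrm I(u,p):=\lim_{r\downarrow0}\mathbf I(r)\in[1,\infty).
\]
\end{definition}

The blow-ups of $u$ at $p$ are the limits of the maps
\[
u_r(x):=\frac{u(rx)}{r\ell(r)} .
\]

\begin{theorem}\label{t:degree}
Let $u$ be as in Proposition \ref{p:freq}, let $p\in\Crit(u)$ and let $I=\mathrm I(u,p)$.
\begin{itemize}
\item[(i)] $I=I_k$ for some $k\geq2$.
\item[(ii)] Every sequence $r_j\downarrow0$ has a subsequence along which $u_{r_j}$ converges to $I^{-1}|x|^If(x/|x|)$, for some link $f:S\to T_{u(p)}M$ of order $k$. The convergence is in $C^1_{\rm loc}(\R^n)$ and in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$.
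\item[(iii)] The point $p$ is isolated in $\Crit(u)$.
\end{itemize}
\end{theorem}

\section{Monotonicity of the frequency}

\begin{proof}[Proof of Proposition \ref{p:freq}]
Fix $a\geq0$ and let $\Psi:=a\sigma(\rho)-\rho$. We claim that $\phi-\Psi$ has no finite local maximum in $B_{r_0}\setminus\{p\}$.

At such a maximum $\phi$ is smooth, $\nabla\phi$ is a multiple of $e=\nabla\rho$, and $\nabla^2\phi\leq\nabla^2\Psi$. The gradient term in \eqref{e:key} therefore vanishes. Since $\Delta\rho=(n-1)/\rho+O(\rho)$, Lemma \ref{l:key} gives
\[
-C_0\leq(n-1)\Psi''+\Psi'\Delta\rho=-(a+1)\Big(\frac{n-1}{\rho}+O(1)\Big).
\]
This is false if $r_0$ is small, independently of $a$. The claim follows.

Take $a=0$. The function $\phi+\rho$ has no finite local maximum at $p$ either, because $\phi$ is differentiable wherever it is finite. Hence $\log\ell(r)=\max_{\overline B_r}(\phi+\rho)$, and $\ell$ is nondecreasing.

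For general $a\ge0$, the claim gives
\begin{equation}\label{e:three}
\log\ell(r)-a\sigma(r)\leq\max_{i=1,2}\big(\log\ell(r_i)-a\sigma(r_i)\big)\qquad\text{for }0<r_1<r<r_2\leq r_0 .
\end{equation}
Suppose that $\ell(r_1)=0$ for some $r_1<r_0$. Taking $r_2=r_0$ and letting $a\to\infty$ in \eqref{e:three}, we find $\lambda\equiv0$ on $B_{r_0}$. As $r_0$ is locally uniform, this argument shows that the interior of $\Crit(u)$ is closed in $L$. It is nonempty, so $u$ is constant, contrary to our hypothesis.

Thus $\ell>0$. Choosing for $a$ the slope of the chord in \eqref{e:three} proves convexity.
\end{proof}

\section{Blow-ups and proof of Theorem \ref{t:degree}}

We first show that the equality case of the three spheres theorem is rigid.

\begin{lemma}\label{l:rigid}
Let $v\in C^1(\R^n,\R^N)$ be weakly conformal and $n$-harmonic, with $v(0)=0$. Suppose that for some $I>1$ its conformal factor satisfies $\max_{\partial B_R}\lambda_v=R^{I-1}$ for all $R>0$. Then $I=I_k$ for some $k\geq2$, $\lambda_v=|x|^{I-1}$, and $v=I^{-1}|x|^If(x/|x|)$ for a link $f$ of order $k$.
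\end{lemma}

\begin{proof}
The function $\chi:=\log\lambda_v-(I-1)\log\rho$ is nonpositive on $\R^n\setminus\{0\}$, vanishes somewhere, and is smooth near its zeros. Apply \eqref{e:key} with $e=\partial_\rho$, $H=0$ and $\Ric_h=0$. Since $\Delta\log\rho+(n-2)\partial_\rho^2\log\rho=0$, we obtain
\begin{equation}\label{e:chi}
\Delta\chi+(n-2)\partial_\rho^2\chi+(n-2)\langle\nabla^{\rm tan}\chi,\nabla\chi\rangle=\lambda_v^2|A(X,\cdot)|^2\geq0,
\end{equation}
where $\nabla^{\rm tan}$ is the part of the gradient tangent to the spheres. We read the left side as a linear elliptic operator applied to $\chi$. By the strong maximum principle the zero set of $\chi$ is open. It is also closed in $\R^n\setminus\{0\}$, so $\chi\equiv0$. Then \eqref{e:chi} gives $A(\partial_\rho,\cdot)=0$.

The rays from the origin are geodesics of $\tilde h=\rho^{2I-2}dx^2$, with arc length $\rho^I/I$. Because $A(\partial_\rho,\partial_\rho)=0$, they are mapped to straight lines. As $v(0)=0$, we get $v=I^{-1}\rho^If(\theta)$ with $|f|=1$.

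Conformality now says that $df\cdot df=I^2g_S$. The equation $\dv(\rho^{(n-2)(I-1)}\nabla v)=0$ becomes
\[
\Delta_Sf+(n-1)I^2f=0 .
\]
Hence $(n-1)I^2=k(k+n-2)$ for an integer $k$, and $k\geq2$ because $I>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degree}]
Since $\mathbf I(r)\to I$ and $\sigma(Rr)-\sigma(r)\to\log R$ as $r\downarrow0$, we have
\begin{equation}\label{e:doubling}
\lim_{r\downarrow0}\frac{\ell(Rr)}{\ell(r)}=R^{I-1}\qquad\text{for every }R>0 .
\end{equation}
The map $u_r$ is weakly conformal for a metric $h_r$ which converges smoothly to the Euclidean one. Its conformal factor is $\lambda_r(x)=\lambda(rx)/\ell(r)$, which is locally bounded uniformly in $r$ by \eqref{e:doubling}. With $\tau=r\ell(r)\to0$, it solves
\[
\dv_{h_r}(\lambda_r^{n-2}\nabla u_r)=\tau\,\mathcal H(\tau u_r,du_r).
\]

By (R1), a subsequence converges in $C^1_{\rm loc}$ to a weakly conformal $n$-harmonic map $v:\R^n\to T_{u(p)}M$ with $v(0)=0$. By \eqref{e:doubling}, $\max_{\partial B_R}\lambda_v=R^{I-1}$ for all $R$. Moreover $\lambda_v(0)=0$, since $p$ is critical. As $\lambda_v$ is continuous, this forces $I>1$. Lemma \ref{l:rigid} and (R2) now give (i) and (ii).

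Every limit has the same conformal factor. Therefore
\begin{equation}\label{e:factor}
\lambda_r\to|x|^{I-1}\quad\text{in }C^\infty_{\rm loc}(\R^n\setminus\{0\})\quad\text{as }r\downarrow0 .
\end{equation}
In particular $\lambda>0$ on $\partial B_r$ for all small $r$, which is (iii).
\end{proof}

\part{Uniqueness of tangent maps}\label{pt:unique}

\section{Power decay}

Throughout this part $p\in\Crit(u)$ and $I=\mathrm I(u,p)=I_k$. Conformal solutions are unaffected when $h$ is multiplied by a constant. We may thus assume that our coordinates cover $\overline B_{e^3}$ and that $p$ is the only critical point there.

Write $x=e^t\theta$ with $\theta\in S$, and define
\[
w:=e^{-It}u,\qquad \psi:=\phi-(I-1)t,\qquad b(t):=e^{\bar\psi(t)},
\]
where $\bar\psi(t)$ is the mean of $\psi(t,\cdot)$ over $S$. All derivatives now refer to the cylinder. We let $\|\cdot\|_{j,t}$ be the $C^{j,1/2}$ norm on $[t-1,t+1]\times S$.

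Convexity in Proposition \ref{p:freq} gives $\lambda\leq C\rho^{I-1}$, so $\psi\leq C$. Theorem \ref{t:degree}(ii) and \eqref{e:factor} give, for every $j$,
\begin{equation}\label{e:apriori}
\|w\|_{j,t}\leq C_jb(t)\leq C_j',\qquad \lim_{t\to-\infty}\|d\psi\|_{j,t}=0 .
\end{equation}

\begin{proposition}\label{p:decay}
There is $\beta>0$ such that $\|d\psi\|_{1,t}+\|\partial_tw\|_{2,t}\leq Ce^{\beta t}$ for all $t\leq0$.
\end{proposition}

The proof uses the two operators
\[
\mathcal L_1:=\partial_t^2+nI\partial_t+\Delta_S+(n-1)I^2,\qquad \mathcal L_2:=(n-1)\partial_t^2+\Delta_S .
\]
Let $P_1$ be the projection of $L^2(S)$ onto the spherical harmonics of degree $k$, and let $P_2$ be the projection onto the constants.

\begin{lemma}\label{l:linear}
There is $\beta_0=\beta_0(n,k)\in(0,1)$ with the following property. Let $\eta:(-\infty,0]\to(0,\infty)$ satisfy $\eta(s)\leq Ce^{\beta_0|s-t|}\eta(t)$ for all $s,t\le 0$. Let $z$ be smooth on $(-\infty,3]\times S$, with $|z|\leq Ce^{\beta_0|t|}$. If $\|\mathcal L_iz\|_{j,t}\leq C\eta(t)$ for $t\leq0$, then for $t\le0$
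\[
\|z-P_iz\|_{j+2,t}\leq C'\eta(t).
\]
When $i=1$, also $\|\partial_tP_1z\|_{j+1,t}\leq C'\eta(t)$.
\end{lemma}

\begin{proof}
Consider an eigenspace of $\Delta_S$ other than the range of $P_i$. On it, $\mathcal L_i$ is an ordinary differential operator with no characteristic root on the imaginary axis. The roots for large eigenvalues tend to $\pm\infty$. Hence, for $\beta_0$ small, all these operators have Green's functions bounded by $Ce^{-2\beta_0|t|}$, and none has a nonzero homogeneous solution on $\R$ which is $O(e^{\beta_0|t|})$.

Multiply $z-P_iz$ by a cutoff which equals $1$ for $t\leq-1$ and $0$ for $t\geq0$. Each mode of the product is then the convolution of its right side with the Green's function. Minkowski's inequality gives
\[
\|(z-P_iz)(t)\|_{L^2(S)}\leq C\int_{-\infty}^0e^{-2\beta_0|t-s|}\eta(s)\,ds\leq C\eta(t).
\]
Interior Schauder estimates give the first claim.

The function $y=P_1z$ solves $y''+nIy'=P_1\mathcal L_1z$. The growth bound excludes the homogeneous solution $e^{-nIt}$. So $y'(t)=\int_{-\infty}^te^{-nI(t-s)}P_1\mathcal L_1z(s)\,ds$, and the second claim follows.
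\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
Let $\beta=\beta_0/2$, and for $t\leq0$ put
\[
\eps(t):=\sup_{s\leq0}e^{-\beta|s-t|}\big(\|d\psi\|_{1,s}+e^{\beta s}\big).
\]
Then $\eps(s)\leq e^{\beta|s-t|}\eps(t)$ and $e^t\leq\eps(t)^2$. By \eqref{e:apriori}, $\eps(t)\to0$ as $t\to-\infty$, and $b(s)\leq Ce^{\beta|s-t|}b(t)$. Thus both $\eps b$ and $\eps^2$ are admissible weights in Lemma \ref{l:linear}. We will show that
\begin{equation}\label{e:quadratic}
\|d\psi\|_{1,t}\leq C\eps(t)^2 .
\end{equation}
We use throughout that $e^{-2t}h=dt^2+g_S+O(e^{2t})$, with all derivatives, and that $\rho\lambda=e^{It+\psi}\leq Ce^t$.

\emph{Step 1: the map.} The equation $\Delta_{\tilde h}u=H$ reads
\[
u_{tt}+(n-2)Iu_t+\Delta_Su=-(n-2)\langle d\psi,du\rangle+O(e^{t}e^{It}b),
\]
where the error bound holds for all derivatives. Hence $\|\mathcal L_1w\|_{1,t}\leq C\eps b$. With $y:=P_1w$, Lemma \ref{l:linear} yields
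\begin{equation}\label{e:w}
\|w-y\|_{3,t}+\|w_t\|_{2,t}\leq C\eps b .
\end{equation}

\emph{Step 2: the conformal factor.} Take $e=\partial_\rho$ in \eqref{e:key} and multiply by $\rho^2$. We have $|A|_{\tilde h}\leq C(\rho\lambda)^{-1}$, so the term containing $H$ is $O(e^t)$. We find
\[
\mathcal L_2\psi=-(n-2)|\nabla_S\psi|^2+(\rho\lambda)^2|A(X,\cdot)|_{\tilde h}^2+O(e^t),
\]
again with derivatives. The first derivatives of $u$ are tangent to the immersion. So for any coordinate field $\partial_j$ on the cylinder,
\[
A(\partial_t,\partial_j)=\big(\partial_j(u_t-Iu)\big)^\perp=\big(\partial_j(e^{It}w_t)\big)^\perp .
\]
By \eqref{e:w}, it follows that $\|\mathcal L_2\psi\|_{0,t}\leq C\eps^2$. Applying Lemma \ref{l:linear}, and also averaging over $S$, we get
\begin{equation}\label{e:psi}
\|\psi-\bar\psi\|_{2,t}+\|\bar\psi''\|_{0,t}\leq C\eps^2 .
\end{equation}

\emph{Step 3: the radial mode.} It remains to bound $\bar\psi'$. Conformality gives
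\[
|w_t+Iw|^2=e^{2\psi},\qquad|\nabla_Sw|^2=\big(n-1+O(e^{2t})\big)e^{2\psi}.
\]
We integrate these identities over $S$. The cross terms between $y$ and $w-y$ vanish by orthogonality. Using \eqref{e:w} and \eqref{e:psi}, and with norms in $L^2(S)$, we obtain
\[
I^2\|y\|^2+2I\langle y,y'\rangle=|S|b^2+O(\eps^2b^2),\qquad I^2\|y\|^2=|S|b^2+O(\eps^2b^2).
\]
For $t$ sufficiently negative, these relations imply
\[
(\log\|y\|)'=O(\eps^2),\qquad \bar\psi=\log\big(I\|y\|/\sqrt{|S|}\big)+O(\eps^2).
\]
Therefore $\bar\psi(t)-\bar\psi(t-1)=O(\eps^2)$. Together with the bound on $\bar\psi''$ in \eqref{e:psi}, this gives $\bar\psi'=O(\eps^2)$. On any bounded range of $t$ the same bound is trivial. This proves \eqref{e:quadratic}.

\emph{Step 4: absorption.} Choose $t_0<0$ such that the right side of \eqref{e:quadratic} is at most $\eps(t)/2$ for $t\leq t_0$. For such $t$, split the supremum defining $\eps(t)$ at $s=t_0$. This gives
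\[
\eps(t)\leq\tfrac12\eps(t)+Ce^{\beta t}.
\]
Hence $\eps(t)\leq Ce^{\beta t}$, and \eqref{e:w} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Discreteness is Theorem \ref{t:degree}(iii), and smoothness off $\Crit(u)$ is (R2).

By Proposition \ref{p:decay}, $b(t)$ has a positive limit $b_\infty$ as $t\to-\infty$, and $w(t,\cdot)$ converges in $C^2(S)$ at the rate $e^{\beta t}$. By Theorem \ref{t:degree}(ii) the limit is $cf$, where $c=b_\infty/I$ and $f$ is a link of order $k$. Since $\exp_{u(p)}^{-1}(q)=q+O(|q|^2)$ in $\R^N$, we obtain \eqref{e:expansion} and its differentiated form. If $u$ is a Smith map, the identity $u^*\omega=\lambda^n\vol_h$ passes to $C^1$ limits of the maps $u_r$. So the cone over $f$ is calibrated by $\omega_{u(p)}$.

By \eqref{e:apriori}, in the coordinates $x$ we have $|D^ju|\leq C_j|x|^{I-j}$ for all $j$ and $x\neq0$. Hence $u\in C^{j,\alpha}$ near $p$ whenever $j+\alpha\leq I$.

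Conversely, suppose that $u\in C^{j,\alpha}$ with $j+\alpha>I$. Comparing \eqref{e:expansion} with the Taylor expansion, we see that $|x|^If(x/|x|)$ is a homogeneous polynomial of degree $I$. Its restriction to $S$ then contains only spherical harmonics of degree at most $I$. However,
\[
k^2-I_k^2=\frac{k(k-1)(n-2)}{n-1}>0,
\]
which is a contradiction. \qed

\part{Consequences and examples}\label{pt:cons}

\section{Counting critical points}

The following estimate is an analogue of Jensen's bound for the zeros of a holomorphic function. Each term on its left side is at least $(I_2-1)^{n-1}$.

\begin{theorem}\label{t:count}
Let $u$ be nonconstant and as in Assumption \ref{a:main}. For $r\leq r_0/8$,
\[
\sum_{q\in\Crit(u)\cap B_r}\big(\mathrm I(u,q)-1\big)^{n-1}\leq C(n)\Big(1+\log\frac{\sup_{B_{8r}}\lambda}{\sup_{B_r}\lambda}\Big)^{n-1}.
\]
\end{theorem}

\begin{proof}
Rescale so that $r=1$. As $r_0$ is small, we may assume that $C_0\leq1$ and that $h$ is close to the Euclidean metric on $B_8$. Put
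\[
U:=1+\log\sup_{B_8}\lambda-\phi\geq1,\qquad a:=\inf_{B_1}U,
\]
and write $\Delta_nU=\dv(|\nabla U|^{n-2}\nabla U)$.

Taking $e$ parallel to $\nabla\phi$ in Lemma \ref{l:key} gives $-\Delta_nU\geq-|\nabla U|^{n-2}$ off $\Crit(u)$. Near a critical point $q$, with $\rho_q$ the distance from $q$, \eqref{e:factor} gives $\nabla U=-(\mathrm I(u,q)-1)\rho_q^{-1}\nabla\rho_q+o(\rho_q^{-1})$. Therefore, as distributions,
\begin{equation}\label{e:riesz}
-\Delta_nU+|\nabla U|^{n-2}\geq|S|\sum_q\big(\mathrm I(u,q)-1\big)^{n-1}\delta_q .
\end{equation}

The truncations $U_j=\min\{U,j\}$ are locally Lipschitz supersolutions of the operator on the left. Its lower order term is at most $|\nabla U_j|^{n-1}+U_j^{n-1}$. Trudinger's weak Harnack inequality \cite{Tru} thus applies and gives $\|U\|_{L^\gamma(B_3)}\leq C(n,\gamma)a$ for every $\gamma<\infty$.

Let $\zeta$ be a cutoff between $B_2$ and $B_3$. Testing with $\zeta^nU_j^{-1/2}$, using Young's inequality and letting $j\to\infty$, we get
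\[
\int_{B_2}|\nabla U|^nU^{-3/2}\leq C\int_{B_3}U^{n-3/2}\leq Ca^{n-3/2}.
\]
By H\"older's inequality,
\[
\int_{B_2}|\nabla U|^{n-1}\leq\Big(\int_{B_2}|\nabla U|^nU^{-3/2}\Big)^{\frac{n-1}n}\Big(\int_{B_2}U^{\frac{3(n-1)}2}\Big)^{\frac1n}\leq Ca^{n-1}.
\]
To conclude, test \eqref{e:riesz} with a cutoff between $B_1$ and $B_2$.
\end{proof}

\section{Proof of Corollary \ref{c:general}}

\emph{Part (i).} This follows from Theorem \ref{t:main}, since $I_k\geq I_2=\sqrt{2n/(n-1)}$ for $k\ge2$.

\emph{Part (ii).} Call the two maps $u$ and $u'$. If one is constant, the other has a non-discrete critical set and is the same constant. Otherwise $L':=L\setminus(\Crit(u)\cup\Crit(u'))$ is connected. It suffices to show that the interior of $\{u=u'\}$ is closed in $L'$.

At a point $q\in L'$ in the closure of this interior, all derivatives of $u$ and $u'$ agree. The local images near $u(q)$ are graphs over the same oriented plane. Their mean curvature is the same smooth function of the point and the tangent plane. The difference $z$ of the graphing functions therefore satisfies
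\[
|a^{ij}\partial_{ij}z|\leq C(|z|+|Dz|),
\]
with smooth scalar elliptic coefficients $a^{ij}$, and $z$ vanishes to infinite order at a point. By Aronszajn's theorem \cite{Aro}, the local images coincide.

Now $u^{-1}\circ u'$ is a local conformal diffeomorphism of $(L,h)$ which has the $2$-jet of the identity at $q$. In dimension $n\geq3$ a conformal map is determined by its $2$-jet at a point \cite[Chapter IV]{Kob}. So $u=u'$ near $q$.

\emph{Part (iii).} All tangent planes of $u$ are calibrated, so no cancellation occurs in $T$. Hence $T$ is a semicalibrated integral cycle with support $u(L)$. The main theorem of \cite{MPSS} states that an $n$-dimensional integral current semicalibrated by a $C^{2,\kappa}$ form has a countably $(n-2)$-rectifiable interior singular set. As explained there, it applies in a Riemannian ambient manifold after an isometric embedding.

The set $\Crit(u)$ is finite, and away from it $u$ is locally bi-Lipschitz onto its image. Therefore $Z$ is closed and countably $(n-2)$-rectifiable, and $L\setminus Z$ is connected. Moreover $\Crit(u)\subset Z$. Indeed, otherwise some link of order $k\geq2$ would take values in an $n$-plane, giving a local isometry between $(n-1)$-spheres of radii $I_k>1$ and $1$. Thus $u:L\setminus Z\to\Reg T$ is a proper surjective local diffeomorphism, hence a finite covering.

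\emph{Part (iv).} We may assume that $u$ is nonconstant. Here $C_0=0$. We repeat the proof of Proposition \ref{p:freq} with $\Psi=a\log\rho-\delta\rho$ and let $\delta\downarrow0$. This shows that, about any center, $\log\max_{\partial B_r}\lambda$ is nondecreasing and convex in $\log r$ on $(0,\infty)$. Let $I_\infty-1$ be its slope at infinity. The growth hypothesis gives $I_\infty<I_2$.

If $I_\infty>1$, the compactness argument for Theorem \ref{t:degree}, with $r\to\infty$, produces a map as in Lemma \ref{l:rigid} with $I=I_\infty$. This is impossible, so $I_\infty=1$. Then $\max_{\partial B_r}\lambda$ is independent of $r$ and equals the value at the center. Since the center is arbitrary, $\lambda$ is constant. Now \eqref{e:key} gives $A=0$, so $u$ is affine. \qed

\section{Examples and proof of Corollary \ref{c:special}}\label{s:examples}

Let $f$ be a link of order $k\geq2$. The computation in Lemma \ref{l:rigid} shows that
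\begin{equation}\label{e:example}
v(x)=|x|^{I_k}f(x/|x|)
\end{equation}
is a $C^1$ weakly conformal $n$-harmonic map with a critical point at the origin. Links of every order exist: take a suitably normalized orthonormal basis of the spherical harmonics of degree $k$ \cite{dCW}. The case $k=2$ shows that the exponents in Corollary \ref{c:general}(i) and (iv) cannot be improved. The same maps show that the power $n-1$ in Theorem \ref{t:count} is sharp.

\begin{proof}[Proof of Corollary \ref{c:special}]
At a critical point, Theorem \ref{t:main} provides a minimal immersion $f$ into a unit sphere. It has constant curvature $K=I_k^{-2}\in(0,1)$, and its cone is calibrated.

In case (i), $f$ is an almost complex curve in the nearly K\"ahler $S^6$. Sekigawa \cite{Sek} proved that such a curve of constant curvature has $K\in\{0,\frac16,1\}$. Hence $I_k=\sqrt6$ and $k=3$.

In case (ii), $f$ is a totally real $3$-fold in $S^6$. Ejiri \cite{Ej1} proved that constant curvature forces $K\in\{\frac1{16},1\}$. Hence $I_k=4$ and $k=6$.

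In case (iii), $f$ is minimal and Legendrian in $S^{2n-1}$. It projects to a minimal totally real isometric immersion of dimension $n-1\geq2$ in $\mathbb{CP}^{n-1}$. By \cite{Ej2}, such an immersion of constant curvature is totally geodesic or flat, so $K\in\{0,1\}$. There are therefore no critical points.

The regularity assertions follow from Theorem \ref{t:main}.
\end{proof}

The values $K=\frac16$ and $K=\frac1{16}$ are attained by the Bor\r{u}vka sphere and by Ejiri's immersed $3$-sphere \cite{Sek,Ej1}. For these links, and a suitable orientation of the domain, \eqref{e:example} is an associative or coassociative Smith map into $\R^7$ with a critical point. By Theorem \ref{t:main}, its H\"older regularity is exactly that stated in Corollary \ref{c:special}.

\end{document}
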